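\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Large friction for weakly rotating Couette flow]{Sustained transition and large friction for the 3D Couette flow under weak rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D Couette flow in a shear-periodic box, in a frame rotating at rate $\Omega$ about the flow direction. This flow is linearly stable for all $\Omega$ and all viscosities $\nu>0$. We prove that if $\nu^{1/3}\ll|\Omega|\le1$, then the unforced equations have a time-periodic solution whose mean dissipation is at least $c(|\Omega|^3/\nu)^{1/10}$ times the laminar one. Once in each period, this solution is exponentially close to the Couette flow. If the box is not prescribed, the dissipation ratio is unbounded for every $\nu>0$ and every $\Omega\ne0$. The case $\Omega=0$ is left open.
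\end{abstract}

\maketitle

\section{Introduction}

We consider the incompressible Navier--Stokes equations at Reynolds number $\nu^{-1}$, written in a frame rotating at rate $\Omega$ about the $x$-axis:
\begin{equation}\label{NS}
\pa_tv-\nu\Delta v+v\cdot\nabla v+2\Omega e_1\times v+\nabla p=0,\qquad \nabla\cdot v=0 .
\end{equation}
The Couette flow $(y,0,0)$ is a steady solution for every $\Omega$. The perturbation $u=v-(y,0,0)$ solves
\begin{equation}\label{NSp}
\pa_tu-\nu\Delta u+y\pa_xu+u^2e_1+2\Omega e_1\times u+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0 .
\end{equation}
We work on $\T\times\R\times\T$ with $\T=\R/2\pi\Z$. We ask $u$ and $p$ to have zero mean and to be \emph{shear-periodic} with some period $L$:
\[
(u,p)(t,x+Lt,y+L,z)=(u,p)(t,x,y,z).
\]
This is the standard setting for homogeneous shear turbulence \cite{SDJ}. For a time-periodic solution, let $\langle\cdot\rangle$ be the average over the box and over one period. The energy identity gives
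\[
\cD(u):=\langle|\nabla v|^2\rangle=1+\langle|\nabla u|^2\rangle=1-\nu^{-1}\langle u^1u^2\rangle .
\]
Thus $\cD(u)$ is the mean dissipation, and also the mean shear stress, divided by its laminar value.

Since Reynolds \cite{Rey}, transition has meant two things: a small disturbance of a linearly stable flow fails to die out, and the friction leaves the laminar law. Most rigorous work concerns the disturbances that do die out. For $\Omega=0$, Wei and Zhang \cite{WZ} proved stability on $\T\times\R\times\T$ for data of size $c\nu$ in $H^2$, improving the threshold $\nu^{3/2}$ of Bedrossian, Germain and Masmoudi \cite{BGM}. Chen, Wei and Zhang \cite{CWZ} extended this to the no-slip channel. Thresholds for rotation about the spanwise axis are studied in \cite{CDW}.

Much less is known above the threshold. Self-sustained motions have been studied numerically and by formal asymptotics \cite{Wal,Hall}. Bian, Grenier, Iooss and Yang \cite{BGIY} recently reported a computer-assisted construction of non-laminar steady states of plane Couette flow at all large Reynolds numbers. The dissipation ratio of these states is $1+O(\nu^{1/2})$, so it tends to the laminar value. The Doering--Constantin bound \cite{DC} allows a ratio of order $\nu^{-1}$. This suggests the following question.

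\smallskip
{\it Can a linearly stable shear flow sustain, for all time, a motion whose friction exceeds the laminar friction by a factor that is unbounded as $\nu\to0$?}
\smallskip

We know of no published example. We show that the answer is yes for the Couette flow as soon as a weak streamwise rotation is present.

\begin{Theorem}\label{thm1}
There are absolute constants $c,C>0$ with the following property. Let $0<|\Omega|\le1$ and $\Lambda:=(|\Omega|^3/\nu)^{1/5}\ge C$. Then, for some $L\in[1,2]$, the system \eqref{NSp} has a smooth, time-periodic, shear-periodic solution such that
\begin{align}
&\cD(u)\ge c\Lambda^{1/2},\label{main1}\\
&\|u(0)\|_{C^r}\le C_r\nu^{-r}e^{-c\Lambda}\quad\text{for every integer } r\ge0 .\label{main2}
\end{align}
Here $C_r$ depends only on $r$.
\end{Theorem}

\begin{Theorem}\label{thm2}
Let $\nu>0$, $\Omega\ne0$ and $M>0$ be arbitrary. Then \eqref{NSp} has a smooth bounded solution on $\R^3$ which is periodic in $t,x,z$, is shear-periodic in $y$, and satisfies $\cD(u)\ge M$.
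\end{Theorem}

Several comments are in order.

\begin{itemize}
\item[1.] In the boxes of Theorem \ref{thm1} the Couette flow is linearly exponentially stable (Lemma \ref{stable}). The transition is therefore subcritical.

\item[2.] For fixed $\Omega\ne0$, \eqref{main1} reads $\cD\gtrsim\nu^{-1/10}$. If $|\Omega|\ge\nu^{1/3-\epsilon}$, the friction ratio is still a positive power of the Reynolds number, and the initial perturbation is smaller than every power of $\nu$ in every Sobolev norm. So there is no finite threshold exponent, even when transition is required to be permanent.

\item[3.] Let $R_t$ be the rotation by the angle $\Omega t$ about the $x$-axis. Then $\Omega e_1\times\mathbf x+R_tv(t,R_t^{-1}\mathbf x)$ solves the usual Navier--Stokes equations, with no Coriolis term and no force. The theorems thus describe a uniform shear carried by an arbitrarily weak rigid streamwise vortex.

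\item[4.] The result falls short of the classical problem. We have not proved anything for $\Omega=0$ or for no-slip walls, and the rotation is essential to our argument. The exponent $1/10$ is far from the exponent $1$ of Kolmogorov scaling.
\end{itemize}

Several ingredients of the proof are classical. The amplification caused by streamwise rotation is the one found by Pedley \cite{Ped} for the rotating pipe, and the analogy between rotation and buoyancy is well known \cite{Bra}. A single Kelvin wave is an exact solution at any amplitude \cite{CC}; compare the runaway modes of homogeneous convection \cite{Cal}. Nonlinear echoes near the Couette flow are studied in \cite{Van,BM,DM}, and time-dependent exponential weights go back to \cite{FT}. Here the echoes are closed into an exact cycle of large bursts. The bursts are far from the perturbative regime, and we obtain the lower bound that closes the cycle from the holomorphic dependence on their amplitude.

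\medskip
\noindent{\bf Notations.} For $\al=(n,j)\in\Z^2$ we put $|\al|=\max(|n|,|j|)$, and we write $w_j=(1,j)$. From Section 2.2 on, $c$ and $C$ denote positive constants independent of $N$, $A$, $T$ and of $\sigma\in[\sigma_0/2,\sigma_0]$, and $N$ is assumed large.

\section{Key ingredients of the proof}

\subsection{Reduction to a planar system}
The reflection $z\mapsto-z$ changes the sign of $\Omega$, so we assume $\Omega>0$. Fix $(k,l)=K(\cos\vartheta,\sin\vartheta)$ with $k>0$ and $l>2\Omega k$. Put
\[
\mathbf e=(\cos\vartheta,0,\sin\vartheta),\qquad \mathbf f=(-\sin\vartheta,0,\cos\vartheta),\qquad \varpi=\sin\vartheta-2\Omega\cos\vartheta,
\]
\begin{equation}\label{Gm}
\Gamma^2=2\Omega\Big(\frac lk-2\Omega\Big),\qquad m=\frac{\nu K^3}{k\Gamma}.
\end{equation}
We look for a solution depending only on $X=kx+lz$, $Y=Ky$ and $t'=t\cos\vartheta$, of the form
\begin{equation}\label{ansatz}
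u=\frac{\Gamma\cos\vartheta}{K}\,(\tilde u_1\mathbf e+\tilde u_2e_2)+\frac{\varpi}{K}\,b\,\mathbf f .
\end{equation}
We have $e_1=\mathbf e\cos\vartheta-\mathbf f\sin\vartheta$ and $\mathbf e\times u=u^2\mathbf f-(u\cdot\mathbf f)e_2$. Since $u$ is divergence free, $\mathbf f\times u$ is a gradient. Hence \eqref{NSp} becomes the following system in $(X,Y)$:
\begin{equation}\label{planar}
\left\{\begin{aligned}
&\Gamma^{-1}\big[(\pa_{t'}+Y\pa_X)\tilde u+\tilde u_2e_1\big]+\tilde u\cdot\nabla\tilde u+\nabla\tilde p=be_2+m\Delta\tilde u,\qquad\nabla\cdot\tilde u=0,\\
&\Gamma^{-1}(\pa_{t'}+Y\pa_X)b+\tilde u\cdot\nabla b=\tilde u_2+m\Delta b .
\end{aligned}\right.
\end{equation}
Moreover,
\begin{equation}\label{diss}
\cD(u)\ge\varpi^2\langle|\nabla b|^2\rangle .
\end{equation}

We take $m$ slightly below $1$. For a small $\sigma>0$, set
\[
m=(1+\sigma^2)^{-3/2},\qquad t'=\sigma\tau,\qquad \mu=\frac2{3\sigma^2},\qquad N=\frac32\sigma^3\Gamma .
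\]
Given $T>0$, we expand $U=(\tilde u,b)$ as
\begin{equation}\label{series}
U=\sum_{\al\ne0}U_\al(\tau)\sin\big(\xi_\al(\tau)\cdot(X,Y)\big),\qquad \xi_\al=\big(n,\sigma(jT-n\tau)\big),\qquad U_{-\al}=-U_\al .
\end{equation}
All sequences below are odd in $\al$. Let $\rho_\al=|\xi_\al|$ and $(\xi_1,\xi_2)^\perp=(-\xi_2,\xi_1)$. We write $U_\al=(\tilde u_\al,b_\al)$ with $\tilde u_\al=v_\al\xi_\al^\perp/\rho_\al$, and we identify $U_\al$ with $(v_\al,b_\al)$. Then \eqref{planar} reads
\begin{equation}\label{ode}
\dot U_\al=\mathcal L_\al U_\al+NB(U,U)_\al,\qquad
\mathcal L_\al=N\mu\begin{pmatrix}-m\rho_\al^2&n/\rho_\al\\ n/\rho_\al&-m\rho_\al^2\end{pmatrix}-\frac{\dot\rho_\al}{\rho_\al}\begin{pmatrix}1&0\\0&0\end{pmatrix},
\end{equation}
where
\[
B(U,U')_\al=-\mu P_\al\sum_{\al'+\al''=\al}(\tilde u_{\al'}\cdot\xi_{\al''})\,U'_{\al''}
\]
and $P_\al$ projects the velocity orthogonally to $\xi_\al$. We allow complex coefficients in \eqref{ode}.

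The system \eqref{ode} has two symmetries. It is invariant under $U_{(n,j)}\mapsto(-1)^jU_{(n,j)}$. It is also invariant under a time shift by $T$ combined with a relabelling, because $\xi_{(n,j+n)}(\tau+T)=\xi_{(n,j)}(\tau)$.

\subsection{Linear effects}
Since $|\dot\rho_\al/\rho_\al|\le1$, the symmetric matrix $\mathcal L_\al$ satisfies
\begin{equation}\label{lam}
\mathcal L_\al\le N\lambda_\al+1,\qquad \lambda_\al:=\mu\big(|n|/\rho_\al-m\rho_\al^2\big).
\end{equation}
In particular $\lambda_{w_j}(\tau)=\gamma(\tau-jT)$, where
\[
\gamma(\tau)=\mu\big[(1+\sigma^2\tau^2)^{-1/2}-m(1+\sigma^2\tau^2)\big].
\]
Note that $\gamma(\pm1)=0$. Put $G(\tau)=\int_1^\tau\gamma$. As $\sigma\to0$,
\begin{equation}\label{limit}
\gamma\to1-\tau^2,\qquad G\to-\tfrac13(\tau-1)^2(\tau+2)
\end{equation}
in $C^2_{\rm loc}$. Hence, for small $\sigma$,
\begin{equation}\label{Gq}
-2(\tau-1)^2\le G(\tau)\le-\tfrac12(\tau-1)^2\qquad\text{on }[0,3].
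\end{equation}
So the wave $w_0$ grows exponentially for $|\tau|<1$, peaks at $\tau=1$, and then decays for ever. The wave $w_j$ does the same with a delay $jT$.

\begin{Lemma}\label{wave}
The equation $\dot E=\mathcal L_{w_0}E$ has real solutions $E^\pm$ on $[0,3]$ with these properties.
\begin{itemize}
\item[(i)] $E^+(0)=e^{NG(0)}(1,1)$, and both components of $E^+$ lie between $ce^{NG}$ and $Ce^{NG}$.
\item[(ii)] $E^-(0)=(1+\epsilon_N,-1+\epsilon_N)$ with $|\epsilon_N|\le C/N$, and $|E^-(\tau)|\le Ce^{-3N\tau}$.
\end{itemize}
\end{Lemma}

For $E\in\C^2$, we denote by $[E]_\al$ the odd sequence supported on $\pm\al$ whose value at $\al$ is $E$.

\subsection{Nonlinear interaction}
We call $j$ the \emph{class} of the mode $(n,j)$. All wave vectors of class $0$ are parallel, so
\begin{equation}\label{null}
\tilde u_{(n',0)}\cdot\xi_{(n,j)}=\tilde u_{(n',0)}\cdot(0,\sigma jT).
\end{equation}
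This null structure has two consequences. Modes of class $0$ do not interact with each other, so $[AE^+]_{w_0}$ is an exact solution for every amplitude $A$. Also, when this wave transports another mode, it loses a factor $|j|$ rather than $|\al|$.

The cycle is closed by the echo
\[
w_0-w_{-1}\to(0,1),\qquad (0,1)+w_0\to w_1 ,
\]
in which two successive waves create the next one. If the echo is produced at time $\tau$, its gain over one cycle is about $e^{N\Phi(\tau)}$, where
\[
\Phi(\tau)=2G(\tau)+G(\tau+T)-G(\tau-T).
\]
The maximum of $\Phi$ changes sign at a value of $T$ between $4/3$ and $7/5$. We will use $T$ as a shooting parameter near this value.

A burst of amplitude $A$ lasts for a time $N^{-1/2}$, and it can amplify other modes by a factor $e^{CA\sqrt N}$. We can therefore afford $A=c\sqrt N$. The mean dissipation is then of order $A^2N^{-1/2}\sim\sqrt N$.

\subsection{Weighted norms}
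The next lemma provides an exponential envelope for all the modes.

\begin{Lemma}\label{weights}
There are absolute constants $\frac43<T_-<T_+<\frac75$, $0<\delta\le\kappa\le10^{-4}$ and $\sigma_0>0$ with the following property. For $\sigma\le\sigma_0$ and $T\in[T_-,T_+]$ there are Lipschitz functions $p,q,r$ on $[0,T]$, depending continuously on $T$, such that
\[
g_\al=-p|j+n|-q|j|-r|j-n|
\]
satisfies:
\begin{itemize}
\item[(i)] $p,r\ge0$, $q\ge\frac1{10}$, and $g_\al(0)\le-|\al|/10$.
\item[(ii)] $(1-\delta)G\le g_{w_0}\le G+\frac1{50}$, $|\dot g_{w_0}|\le2$, and $g_{w_{-1}}(0)=(1-\delta)G(T)$.
\item[(iii)] Almost everywhere, $\lambda_\al-\dot g_\al\le0$ for $\al\in\{\pm w_1,\pm w_{-1}\}$, and $\lambda_\al-\dot g_\al\le-|\al|/40$ for all other $\al\ne\pm w_0$. If $|n|\ge2$, then $\lambda_\al-\dot g_\al\le-|\al|$.
\item[(iv)] $g_{(n,j)}(T)\le g_{(n,j-n)}(0)-|j|/105$.
\item[(v)] The number $\Psi:=g_{w_1}(T)-G(0)$ satisfies $|\Psi|\le2\cdot10^{-4}$, and $\Psi\le-2\kappa$ if $T=T_+$.
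\item[(vi)] If $T=T_-$, then $\Phi(\tau_0)\ge2\kappa$ for some $\tau_0\in[0.3,0.4]$.
\end{itemize}
\end{Lemma}

From now on $\sigma\in[\sigma_0/2,\sigma_0]$ and $T\in[T_-,T_+]$. We define
\[
\|V\|_0=\sum_\al e^{-Ng_\al(0)}|V_\al|,\qquad
\cB_T=\big\{V:\ \|V\|_0\le e^{-N/200},\ V_{w_0}\in\C E^-(0)\big\}.
\]
For $A\in\C$, $\varsigma=\pm1$ and $V\in\cB_T$, we solve \eqref{ode} on $[0,T]$ with the data
\begin{equation}\label{data}
U(0)=[AE^+(0)]_{w_0}+[\varsigma AE^+(T)]_{w_{-1}}+V .
\end{equation}
We then relabel the final state and decompose it in the same way:
\begin{equation}\label{return}
\big(\varsigma^jU_{(n,j+n)}(T)\big)_{n,j}=[fE^+(0)]_{w_0}+[\varsigma AE^+(T)]_{w_{-1}}+V',\qquad V'_{w_0}\in\C E^-(0).
\end{equation}
This defines a number $f$ and a sequence $V'$. Let $f_0(A,T)$ be the value of $f$ for $\varsigma=1$ and $V=0$.

\begin{Proposition}\label{period}
There is $c_0\in(0,1)$ such that, for $|A|\le A_0:=c_0\sqrt N$, the solution exists on $[0,T]$, depends holomorphically on $A$, and satisfies
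\[
V'\in\cB_T,\qquad |f|\le e^{N(\Psi+\delta)},\qquad |f-\varsigma f_0(A,T)|\le1,\qquad \sup_{[0,T]}|U_{w_0}-AE^+|\le1 .
\]
\end{Proposition}

\begin{Proposition}\label{echo}
There is a real $A_*\in[c\sqrt N,A_0]$ such that $|f_0(A_*,T_-)|\ge e^{\kappa N}$.
\end{Proposition}

Lemmas \ref{wave} and \ref{weights} are proved in Sections 3 and 4. The two propositions are proved in Sections 5 and 6.

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
{\bf Step 1.} We construct a periodic solution of \eqref{planar}. Take $A=A_*$, and let $\varsigma$ be the sign of the real number $f_0(A_*,T_-)$. By Propositions \ref{period} and \ref{echo} and Lemma \ref{weights}(v), every real $V\in\cB_T$ gives
\begin{equation}\label{signs}
f>A\ \text{ if }T=T_-,\qquad\qquad f<A\ \text{ if }T=T_+ .
\end{equation}

In the coordinates $e^{-Ng_\al(0)}(v_\al,b_\al)$, the real elements of $\cB_T$ form a convex set $\cB$ that does not depend on $T$. This set is compact for coordinatewise convergence. Let $\pi$ be the nearest-point projection of $\R$ onto $[T_-,T_+]$, and consider the map
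\[
(T,V)\mapsto\big(\pi(T+f-A),V'\big)
\]
from $[T_-,T_+]\times\cB$ to itself. By Lemma \ref{weights}(i), coordinatewise convergence in $\cB$ implies convergence of the data in every Sobolev norm. The map is thus continuous, and it has a fixed point by the Schauder--Tychonoff theorem. By \eqref{signs}, this point has $T_-<T<T_+$. Hence $f=A$ and $V'=V$.

Comparing \eqref{data} with \eqref{return} and using the two symmetries, we extend $U$ to a smooth solution for all $\tau\in\R$ by
\[
U_{(n,j+n)}(\tau+T)=\varsigma^jU_{(n,j)}(\tau).
\]
Four iterations give $U_{(n,j+4n)}(\tau+4T)=U_{(n,j)}(\tau)$. So the function \eqref{series} is $4T$-periodic in $\tau$.

For $|\tau-1|\le N^{-1/2}$, Lemma \ref{wave}, \eqref{Gq} and Proposition \ref{period} give $|b_{w_0}|\ge cA_*$. Also $\|U(0)\|_0\le1$, by Lemma \ref{weights}(ii) and \eqref{Gq}. Therefore
\begin{equation}\label{out}
\langle|\nabla b|^2\rangle\ge cA_*^2N^{-1/2}\ge c\sqrt N,\qquad |U_\al(0)|\le e^{-N|\al|/10}.
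\end{equation}
The field \eqref{ansatz} is shear-periodic, and $L$ can be any positive multiple of $2\pi/(K\sigma T)$.

\smallskip
{\bf Step 2.} We prove Theorem \ref{thm1}. Take $k=1$ and put $l_0=\Lambda^2/\Omega=\Omega^{1/5}\nu^{-2/5}$. For $l\in[l_0,2l_0]$, \eqref{Gm} gives
\[
m=(1+o(1))\,2^{-1/2}(l/l_0)^{5/2}\qquad\text{as }\Lambda\to\infty .
\]
So for large $\Lambda$ there is an integer $l\in[l_0,2l_0]$ such that $m=(1+\sigma^2)^{-3/2}$ with $\sigma\in[\sigma_0/2,\sigma_0]$. For this $l$, both $\Gamma$ and $N$ are comparable to $\Lambda$. Moreover $\varpi\in[\frac12,1]$, $\Gamma\cos\vartheta\le1$ and $1\le K\le C\nu^{-2/5}$. Since $K$ is large, we can take $L\in[1,2]$. Now \eqref{main1} and \eqref{main2} follow from \eqref{ansatz}, \eqref{diss} and \eqref{out}.

\smallskip
{\bf Step 3.} We prove Theorem \ref{thm2}. Take $\sigma=\sigma_0$ and $\Gamma$ large. Define $\vartheta$ and $K$ by
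\[
\tan\vartheta=2\Omega+\frac{\Gamma^2}{2\Omega},\qquad K^2=\frac{m\Gamma\cos\vartheta}{\nu}.
\]
Then \eqref{Gm} holds, and $\varpi\to1$ as $\Gamma\to\infty$. Hence $\cD(u)\ge c\sqrt\Gamma$, which exceeds $M$ for large $\Gamma$. \qed

\section{Estimates of the linearized equations}

We first verify the linear stability claimed in the introduction.

\begin{Lemma}\label{stable}
Let $L\in[1,2]$, $\Omega\in\R$ and $\nu>0$. Every shear-periodic, mean-zero solution of the linearization of \eqref{NSp} at $u=0$ satisfies $\|u(t)\|_{L^2}\le C_\nu e^{-\nu t/2}\|u(0)\|_{L^2}$.
\end{Lemma}

\begin{proof}
Consider the mode with wave vector $\xi=(k,\eta-kt,l)$. The Coriolis force does no work, so $\frac d{dt}|\hat u|\le(\frac12-\nu|\xi|^2)|\hat u|$. If $k\neq0$, then $\int_0^t|\xi|^2\ge t+t^3/12$, which gives the bound. If $k=0$, the Coriolis term is parallel to $\xi$ and is absorbed by the pressure. Since $|\xi|\ge1$, we get $|\hat u(t)|\le(1+t)e^{-\nu t}|\hat u(0)|$.
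\end{proof}

\begin{proof}[Proof of Lemma \ref{wave}]
Write $\rho=\rho_{w_0}$. The sum $S=v+b$ and the difference $D=v-b$ satisfy
\[
\dot S=N\gamma S-\frac{\dot\rho}{2\rho}(S+D),\qquad
\dot D=N\Big(\gamma-\frac{2\mu}\rho\Big)D-\frac{\dot\rho}{2\rho}(S+D).
\]
The ratio $\epsilon=D/S$ solves
\[
\dot\epsilon=-\frac{2N\mu}\rho\,\epsilon-\frac{\dot\rho}{2\rho}(1-\epsilon^2).
\]
If $\epsilon(0)=0$, then $|\epsilon|\le C/N$ on $[0,3]$. Hence $\dot S/S=N\gamma+O(1)$, which gives (i).

The ratio $S/D$ solves the same equation with the sign of the first term reversed. We solve it backward from the value $0$ at $\tau=3$ and get $|S/D|\le C/N$. Then $\dot D/D=N(\gamma-2\mu/\rho)+O(1)\le-3N$, which gives (ii).
\end{proof}

We record a consequence. If $(v,b)=fE^+(0)+f'E^-(0)$, then
\begin{equation}\label{coef}
2fe^{NG(0)}=v+b-\epsilon_N(v-b),\qquad 2f'=v-b .
\end{equation}
In particular, this decomposition is bounded uniformly in $N$.

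\section{Construction of the weights}

In this section we prove Lemma \ref{weights}. Let $\frac43\le T\le\frac75$. On $[0,T]$ define
\[
a_0(\tau)=(1-\delta)G(\tau)+\tfrac1{100}(1-10\tau)_+ .
\]
Let $\tilde a(\tau)=(1-\delta)G(\tau+T)$ for $\tau\le\frac12$, and continue $\tilde a$ along its tangent line for $\tau\ge\frac12$. Put
\[
\psi(\tau)=2a_0(\tau)+\tilde a(\tau)-G(\tau-T),\qquad
a_+(\tau)=G(\tau-T)+\max_{[0,\tau]}\psi,\qquad
a_-=\max(\tilde a,\,2a_0+a_+),
\]
and
\[
p=\frac{a_--a_+-2a_0}4,\qquad q=a_0-\frac{a_++a_-}2,\qquad r=\frac{a_+-a_--2a_0}4 .
\]
With these definitions,
\begin{equation}\label{gvalues}
g_{w_0}=a_0,\qquad g_{(0,j)}=|j|\,\frac{a_++a_-}2,\qquad g_{w_{\pm j}}=a_\pm+(j-1)\frac{a_++a_-}2\quad(j\ge1).
\end{equation}
All these functions have bounded Lipschitz constants. They converge uniformly as $(\sigma,\delta)\to0$, so strict inequalities between them need only be checked for $\sigma=\delta=0$, using \eqref{limit}. Property (ii) is immediate once we know that $a_-(0)=\tilde a(0)$, which is shown in Step 3.

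\smallskip
{\bf Step 1: the choice of $T_\pm$.} Let $\sigma=\delta=0$. Then $\Phi'(\tau)=2(1-\tau^2)-4T\tau$, which vanishes at
\[
\tau_0=\sqrt{1+T^2}-T\in[0.3,0.4].
\]
On $[0,\frac12]$ we have $\psi=\Phi+\frac1{50}(1-10\tau)_+$, and $\Phi'\ge1$ on $[0,\frac1{10}]$. On $[\frac12,T]$, the derivative $\psi'$ is decreasing and negative. So $\psi$ increases on $[0,\tau_0]$ and decreases afterwards. Its maximum is
\[
\Phi_*(T):=\Phi(\tau_0)=\tfrac43(1+T^2)^{3/2}-2T^3-\tfrac43 .
\]
The function $\Phi_*$ is strictly decreasing on $[\frac43,\frac75]$, with $\Phi_*(\frac43)=\frac8{81}>0$ and $\Phi_*(\frac75)<-0.03$. Choose $T_-<T_+$ on either side of its zero, so close that $|\Phi_*|\le10^{-4}$ on $[T_-,T_+]$. Set
\[
\kappa=\tfrac13\min\big(\Phi_*(T_-),-\Phi_*(T_+)\big).
\]
Since $\Psi=\max_{[0,T]}\psi$, properties (v) and (vi) hold for small $\sigma$ and $\delta$.

\smallskip
{\bf Step 2: the signs of $p,q,r$.} We have $p\ge0$ because $a_-\ge2a_0+a_+$. We have $r\ge0$ because $a_+\ge2a_0+\tilde a$ and $a_0\le0$.

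To bound $q$, let $\sigma=\delta=0$. Since $G\le-\frac23$ on $[-\frac75,0]$, we have $a_+\le-0.66$. There are three cases.
\begin{itemize}
\item If $a_-=2a_0+a_+$, then $q=-a_+\ge0.66$.
\item If $a_-=\tilde a$ and $\tau\le\tau_0$, then $a_+=2a_0+\tilde a$. So $q=-\tilde a\ge-G(\frac43)>0.12$.
\item If $a_-=\tilde a$ and $\tau\ge\tau_0$, then $a_0\ge G(0.3)>-0.38$ and $\tilde a\le G(1.6)<-0.43$. So $q>0.16$.
\end{itemize}
Thus $q\ge\frac1{10}$ for small $\sigma$ and $\delta$.

\smallskip
{\bf Step 3: the endpoints.} At $\tau=0$ we have $a_+=2a_0+\tilde a$. Hence $a_-=\tilde a$ and $r=0$, and
\[
g_{(n,j)}(0)=a_0(0)|j+n|+(1-\delta)G(T)|j| .
\]
Both coefficients are below $-\frac1{10}$, which completes the proof of (i).

At $\tau=T$ and $\sigma=\delta=0$, we have $\tilde a<-2$ and $2a_0+a_+>-1.1$. So $p(T)=0$ for small $\sigma$ and $\delta$, and
\[
g_{(n,j)}(T)=a_+(T)|j|+(1-\delta)G(T)|j-n| .
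\]
Therefore
\[
g_{(n,j-n)}(0)-g_{(n,j)}(T)=\big(a_0(0)-a_+(T)\big)|j|\ge\big(\tfrac1{100}-\Psi\big)|j| ,
\]
which gives (iv).

\smallskip
{\bf Step 4: the growth rates.} We claim that, almost everywhere,
\begin{equation}\label{slopes}
\dot a_+\ge\gamma(\tau-T),\qquad \dot a_-\ge\gamma\big(T+\min(\tau,\tfrac12)\big)\ge\gamma(\tau+T).
\end{equation}
The first inequality holds by the definition of $a_+$. The second holds for $\tilde a$, because $\gamma<0$ on $(1,\infty)$. For the other branch $2a_0+a_+$ of $a_-$, it suffices to check that, for $\sigma=0$,
\[
2\gamma(\tau)+\gamma(\tau-T)-\gamma\big(T+\min(\tau,\tfrac12)\big)\ge0.8 .
\]
Indeed, this margin absorbs the slope $-0.2$ coming from the last term of $2a_0$, as well as the errors in $\sigma$ and $\delta$. For $\tau\le\frac12$ the left side equals $2(1-\tau^2)+4T\tau$. For $\tau\ge\frac12$ it is at least $2-2T^2+2T\ge0.88$. This proves \eqref{slopes}.

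Let $\omega=\frac23mT^2$. For $\sigma=0$, the two lower bounds in \eqref{slopes} add up to at least $\frac32-2T^2\ge-2\omega+0.19$. So, for small $\sigma$,
\[
\tfrac12(\dot a_++\dot a_-)\ge-\omega+\tfrac1{20}.
\]
We now check (iii). By oddness we may assume $n\ge0$.

If $n=0$, then $\lambda_\al=-\omega j^2$. By \eqref{gvalues}, $\lambda_\al-\dot g_\al\le-|j|/20$.

If $n=1$, we use that $\gamma(s')-\gamma(s)\le-\frac23m(s'^2-s^2)$ whenever $|s'|\ge|s|$. For $j\ge1$ and $0\le\tau\le T$, this gives
\[
\lambda_{w_{\pm j}}\le\gamma(\tau\mp T)-\omega(j-1)^2 .
\]
By \eqref{gvalues} and \eqref{slopes}, $\lambda_{w_{\pm j}}-\dot g_{w_{\pm j}}\le-(j-1)/20$.

If $n\ge2$ and $m\ge\frac34$, then
\[
\lambda_\al\le-\frac{n^2}{3\sigma^2}-\frac12(jT-n\tau)^2 .
\]
On the other hand, $|\dot g_\al|+|\al|\le C(n+|jT-n\tau|)$ with an absolute constant $C$. So $\lambda_\al-\dot g_\al\le-|\al|$ for small $\sigma$.

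Fixing $\delta\le\kappa$ and $\sigma_0$ small enough finishes the proof. \qed

\section{Nonlinear estimates over one period}

In this section we prove Proposition \ref{period}. The estimates are carried out on the Galerkin truncations of \eqref{ode} and are uniform in the truncation. They pass to the limit, which is the unique smooth solution, and holomorphy in $A$ is preserved by Montel's theorem.

Let $C_1$ be a constant to be fixed below, and put
\[
\chi(\tau)=C_1A_0\int_0^\tau e^{\delta NG(s)}\,ds,\qquad
\|W\|=\sum_\al e^{-N(g_\al+\chi|j|)}|W_\al| .
\]
At $\tau=0$ this is the norm $\|\cdot\|_0$. By \eqref{Gq}, $\chi\le CC_1c_0\delta^{-1/2}$. Once $C_1$ is fixed, we choose $c_0$ so that $\chi\le\delta$. We write $\|W\|_1$ for the same sum with an extra factor $|\al|$, and $\|W\|_1'$ for this last sum without the modes $\pm w_1,\pm w_{-1}$.

\smallskip
{\bf Step 1: bilinear estimates.} Since $p,r\ge0$ and $q-\chi\ge\frac1{12}$, the function $-(g_\al+\chi|j|)$ is nonnegative and subadditive in $\al$. Hence
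\begin{equation}\label{bil}
\|B(W,W')\|\le C\|W\|\,\|W'\|_1 .
\end{equation}
Let $\Pi_0$ be the projection onto class $0$. By \eqref{null}, only pairs of classes $(j,-j)$ with $j\ne0$ contribute to $\Pi_0B$. For such a pair, subadditivity holds with a gain $2(q-\chi)|j|\ge\frac16$. Hence
\begin{equation}\label{bil0}
\|\Pi_0B(W,W')\|\le Ce^{-N/6}\|W\|\,\|W'\|_1 .
\end{equation}

Let $F=[AE^+]_{w_0}$. By Lemmas \ref{wave} and \ref{weights}(ii), $\|F\|\le CA_0e^{\delta NG}$. By \eqref{null}, both $B(F,W)$ and $B(W,F)$ preserve the class and vanish when $W$ is of class $0$. Moreover, if $C_1$ is large enough,
\begin{equation}\label{bilF}
\|B(F,W)\|+\|B(W,F)\|\le C\|F\|\,\|jW\|\le\dot\chi\,\|jW\| .
\end{equation}
Here $jW$ is the sequence $(jW_{(n,j)})$. This fixes $C_1$.

\smallskip
{\bf Step 2: the a priori bound.} Write $U=F+Z+W$, where $Z$ is supported on $\pm w_0$ and $W$ vanishes there. By \eqref{data}, \eqref{Gq} and Lemma \ref{weights}(ii),
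\[
\|W(0)\|\le CA_0e^{\delta NG(T)}+e^{-N/200}\le e^{-\delta N/20},\qquad\|Z(0)\|\le e^{-N/200}.
\]
We make the bootstrap assumption $\|Z\|+\|W\|\le N^{-2}$.

Differentiating the weight in $\|W\|$ produces the term $-N\dot\chi\|jW\|$. By \eqref{bilF}, it absorbs all interactions with $F$. Then \eqref{lam}, Lemma \ref{weights}(iii) and \eqref{bil} give
\[
\frac d{d\tau}\|W\|+\frac N{40}\|W\|_1'\le\|W\|+CN\big(\|Z\|+\|W\|\big)\|W\|_1 .
\]
Since $\|W\|_1\le\|W\|_1'+\|W\|$, Gronwall's inequality yields
\begin{equation}\label{West}
\sup\|W\|+\int\|W\|_1\,d\tau\le Ce^{-\delta N/20}.
\end{equation}

The component $Z$ solves the linear equation with source $NB(W,W)_{w_0}$, and its initial value is a multiple of $E^-(0)$. The linear propagator from $s$ to $\tau$ is bounded by $Ce^{N(G(\tau)-G(s))}$. By Lemma \ref{weights}(ii), it is bounded by $Ce^{N/50}$ in the weighted norm. Using Lemma \ref{wave}(ii), $|\dot g_{w_0}|\le2$, \eqref{bil0} and \eqref{West}, we get
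\begin{equation}\label{Zest}
\|Z(\tau)\|\le Ce^{-N\tau}e^{-N/200}+CNe^{N/50-N/6}\le Ce^{-N\tau-N/200}+e^{-N/8}.
\end{equation}
This closes the bootstrap. It also gives $|U_{w_0}-AE^+|\le\|Z\|\le1$.

\smallskip
{\bf Step 3: the final state.} The modes of $\Pi_0W$ have $|n|\ge2$. In the weighted norm they are damped at rate at least $2N-1$, by Lemma \ref{weights}(iii). Their only source is $N\Pi_0B(W,W)$. Thus \eqref{bil0}, \eqref{West} and \eqref{Zest} give
\[
\|Z(T)\|+\|\Pi_0W(T)\|\le Ce^{-N/8}.
\]
By Lemma \ref{weights}(iv), the relabelling in \eqref{return} does not increase the norm of these modes. It multiplies the norm of a mode of class $j\ne0$ by at most $e^{N(\delta-1/105)|j|}\le e^{-N/110}$. Together with \eqref{coef}, this gives
\[
\|V'\|_0\le Ce^{-N/8}+Ce^{-N/110}\le e^{-N/200}.
\]
So $V'\in\cB_T$. Again by \eqref{coef},
\begin{equation}\label{fest}
|f|\le Ce^{-NG(0)}|W_{w_1}(T)|\le Ce^{N(\Psi+\delta)}\|W(T)\|\le e^{N(\Psi+\delta)} .
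\end{equation}

\smallskip
{\bf Step 4: dependence on $V$.} Let $F+Z^0+W^0$ be the solution with the same $A$ and $\varsigma$, and with $V=0$. By the symmetry $U_{(n,j)}\mapsto(-1)^jU_{(n,j)}$, its coefficient $f$ equals $\varsigma f_0(A,T)$. As in Step 2, the difference $D=W-W^0$ satisfies
\[
\frac d{d\tau}\|D\|+\frac N{40}\|D\|_1'\le\|D\|+CN^{-1}\|D\|_1+CN\big(\|D\|+\|Z-Z^0\|\big)\|W^0\|_1 .
\]
We have $N\int\|W^0\|_1\le1$ by \eqref{West}. Also, $\|D(0)\|+\sup\|Z-Z^0\|\le Ce^{-N/200}$ by \eqref{Zest}. Therefore $\|D(T)\|\le Ce^{-N/200}$. As in \eqref{fest},
\[
|f-\varsigma f_0|\le Ce^{N(\Psi+\delta-1/200)}\le1 .
\]
This completes the proof. \qed

\section{Lower bound for the echo}

In this section we prove Proposition \ref{echo}. Let $T=T_-$, $\varsigma=1$ and $V=0$. By Proposition \ref{period}, $f_0$ is holomorphic in $|A|<A_0$ and bounded there by $e^N$. We compute one Taylor coefficient and then pass to large real amplitudes.

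\begin{Lemma}\label{cubic}
We have $f_0=f_3A^3+O(A^4)$ as $A\to0$, with $f_3\le-ce^{2\kappa N}$.
\end{Lemma}

\begin{proof}
Expand $U$ in powers of $A$. The first-order term consists of $(v_0,b_0)=E^+(\tau)$ at $w_0$ and $(v_-,b_-)=E^+(\tau+T)$ at $w_{-1}$. Write
\[
H=\sigma T,\qquad \xi_{w_0}=(1,\eta_0),\qquad \xi_{w_{\pm1}}=(1,\eta_\pm),\qquad \eta_0=-\sigma\tau,\qquad\eta_\pm=\eta_0\pm H,
\]
and let $\rho_0,\rho_\pm$ be the lengths of these vectors.

A single wave does not interact with itself. So the second-order term lives on $\pm(w_0-w_{-1})$ and $\pm(w_0+w_{-1})$. Among these modes, only $w_0-w_{-1}=(0,1)$ contributes to $w_1$ at third order.

Write the second-order coefficient at $(0,1)$ as a velocity $Qe_1$ and a scalar $\Theta$. By \eqref{ode}, $Q(0)=\Theta(0)=0$ and, with $\omega=\frac23mT^2$,
\[
\dot Q+N\omega Q=-N\mu H\,\frac{\eta_0+\eta_-}{\rho_0\rho_-}\,v_0v_-,\qquad
\dot\Theta+N\omega\Theta=N\mu H\Big(\frac{v_0b_-}{\rho_0}+\frac{v_-b_0}{\rho_-}\Big).
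\]
Both sources are positive, since $\eta_0+\eta_-<0$. Hence $Q,\Theta\ge0$. Integrating over $[\tau-1/N,\tau]$ and using Lemma \ref{wave}, we get
\[
\Theta(\tau)\ge ce^{N(G(\tau)+G(\tau+T))}\qquad\text{for }\tau\ge1/N .
\]

Write the third-order coefficient at $w_1$ as $-(v,b)$. It vanishes at $\tau=0$, and
\[
\frac d{d\tau}\binom vb=\mathcal L_{w_1}\binom vb+N\mu\begin{pmatrix}Qv_0\dfrac{1+\eta_+\eta_-}{\rho_0\rho_+}\\[2mm] Qb_0+\dfrac{H\Theta v_0}{\rho_0}\end{pmatrix}.
\]
The source is nonnegative for small $\sigma$, and the off-diagonal entries of $\mathcal L_{w_1}$ are positive. So $v,b\ge0$, and for $\tau\ge1/N$,
\[
\frac d{d\tau}(v+b)\ge\big(N\gamma(\tau-T)-1\big)(v+b)+cNe^{N(2G(\tau)+G(\tau+T))}.
\]
Keeping only the source on $[\tau_0,\tau_0+1/N]$, we find $(v+b)(T)\ge ce^{N(G(0)+\Phi(\tau_0))}$. By \eqref{coef} and Lemma \ref{weights}(vi),
\[
-f_3\ge\tfrac14e^{-NG(0)}(v+b)(T)\ge ce^{2\kappa N}. \qedhere
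\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{echo}]
Let $\theta\in(0,\frac14)$. Put $A_1=\theta A_0$, $I=[A_1,2A_1]$ and $\mathcal M=\max_I|f_0|$. Let $h(\zeta)$ be the harmonic measure of $I$ in the slit disc $\{|\zeta|<A_0\}\setminus I$.

Let $\mathcal G$ be the Green function of $\C\setminus[1,2]$ with pole at infinity. By the maximum principle,
\[
1-h(\zeta)\le\frac{\mathcal G(\zeta/A_1)}{\min_{|\zeta'|=1/\theta}\mathcal G(\zeta')}\le\frac{C}{\log(1/\theta)}\qquad\text{for }|\zeta|\le A_1 .
\]
We fix $\theta$, independently of $N$, so that the right side is at most $\kappa/2$.

The two-constants theorem \cite[Section 4.3]{Ran} says that a holomorphic function bounded by $\mathcal M$ on $I$ and by $e^N$ in the disc is bounded by $\mathcal M^{h}e^{N(1-h)}$. Since $\mathcal M\le e^N$, it follows that
\[
|f_0(\zeta)|\le\mathcal M^{1-\kappa/2}e^{\kappa N/2}\qquad\text{for }|\zeta|\le A_1 .
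\]
Now $A_1\ge1$, so Cauchy's inequality and Lemma \ref{cubic} give
\[
ce^{2\kappa N}\le|f_3|A_1^3\le\mathcal M^{1-\kappa/2}e^{\kappa N/2}.
\]
Hence $\mathcal M\ge e^{\kappa N}$ for large $N$. We take for $A_*$ a point of $I$ where this maximum is attained.
\end{proof}

\end{document}
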